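\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Yildirim}{Y{\i}ld{\i}r{\i}m}

\begin{document}

\title{Recurring differences between products of two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

De Polignac conjectured in 1849 that every even number $h$ is infinitely often a difference of two primes. There are two main approximations to this statement. Chen \cite{Che} allowed any even $h$ and showed that, for infinitely many primes $p$, the number $p+h$ has at most two prime factors. Zhang \cite{Zh} and Maynard \cite{May} kept both primes and showed that the conjecture holds for some $h$. Pintz \cite{Pin} proved that these $h$ have positive lower density, and that the gaps between them are bounded by an ineffective constant. For explicit densities see \cite{GKKL} and the recent preprint \cite{AT}.

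A product of two distinct primes is called an $E_2$-number. We study the set
\begin{equation}\label{eq:D}
\cD=\{h\ge1:\ n \text{ and } n+h \text{ are both $E_2$-numbers for infinitely many } n\}.
\end{equation}
One expects $\cD$ to contain every positive integer. Since the number of prime factors is prescribed exactly, the parity problem stands in the way, as it does for primes.

Goldston, Graham, Pintz and \Yildirim\ \cite{GGPY} proved that two of the forms in any admissible triple take $E_2$-values together infinitely often. It follows that $\cD$ contains one of $2,4,6$ and has positive lower density. A theorem of this shape leaves open which difference occurs. By itself it cannot place an element of $\cD$ in a class such as $4 \pmod 8$, because no three integers have all their differences in that class.

Prescribed shifts have been reached only with more prime factors. The papers \cite{GGPY2,GGPPSY} treat every shift, for integers with at least three distinct prime factors. The method that recently broke the parity barrier for shifted primes \cite{OAI,LWW,Hu} needs integers with several small prime factors, and does not reach $E_2$-numbers.

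We prove that the analogue of de Polignac's conjecture holds for almost all multiples of $4$, and for at least half of all positive integers.

\begin{theorem}\label{th:1}
There is an absolute constant $\kappa>0$ with the following property. Among any $H$ consecutive terms of an increasing arithmetic progression of positive integers, the number of multiples of $4$ that do not lie in $\cD$ is $O(H^{1-\kappa})$. The implied constant is absolute.
\end{theorem}

\begin{theorem}\label{th:2}
The same bound holds for the number of odd terms $h$ such that neither $h$ nor $2h$ lies in $\cD$.
\end{theorem}

\begin{corollary}\label{cor:1}
We have
\begin{equation}\label{eq:half}
\#\{h\le H:\ h\in\cD\}\ge \frac H2-O(H^{1-\kappa}).
\end{equation}
\end{corollary}

\begin{corollary}\label{cor:2}
There is an effectively computable $H_0$ such that every increasing arithmetic progression of $H_0$ positive multiples of $4$ meets $\cD$. In particular, the gaps in $\cD$ are at most $4H_0$.
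\end{corollary}

For $h\in\cD$ we have $d(n)=d(n+h)=4$ and $\Omega(n)=\Omega(n+h)=2$ infinitely often. So for at least half of all shifts, the Erd\H os--Mirsky problem is solved with the smallest common value that a squarefree composite number allows.

The modulus $4$ and the density $1/2$ are the limits suggested by the parity problem. Let $n$ and $n+h$ be squarefree. If $h$ is odd, then the completely multiplicative function equal to $-1$ at $2$ and to $1$ at the other primes has opposite signs at $n$ and $n+h$. If $h\equiv2\pmod 4$, the same is true of the non-principal character modulo $4$. Sieve arguments are not expected to rule out that Liouville's function imitates one of these two functions on clusters of almost primes (compare the parity discussion in \cite{Pol}). The first possibility would exclude every odd $h$ from $\cD$. This explanation is heuristic; a precise statement about our method is given at the end of Section~\ref{sec:7}. We do not identify any individual element of $\cD$, and it remains open whether $2$ or $4$ is one.

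A simple case shows the idea. Suppose that $12\mid h$, that $p$ is a large prime, and that each of $p\pm h/2$ is a prime or an $E_2$-number. If both are $E_2$-numbers, they differ by $h$. If one of them is a prime $p'$, then $2p$ and $2p'$ differ by $h$. In either case we obtain the required pair without having determined any parity. Linear relations were used in a related way by Heath-Brown \cite{HB} and in \cite{GGPY2}. We construct such a system of relations for every multiple of $4$, using up to nine linear forms.

No known method gives nine prescribed forms at most two prime factors each. We therefore replace each form by a large block of its translates. A family of forms $a_in+b_i$, with $a_i,b_i\in\bZ$ and $a_i>0$, is \emph{admissible} if no prime divides their product for all $n$.

\begin{theorem}\label{th:3}
For every $t$ there is an effectively computable $K_0(t)$ with the following property. Let $K\ge K_0(t)$, and let an admissible family of $tK$ distinct linear forms be divided into blocks $\cL_0,\dots,\cL_{t-1}$ of size $K$. Then there are infinitely many $n$ such that some form in $\cL_0$ takes a prime value, and every other block contains a form whose value is a prime or an $E_2$-number, with all prime factors exceeding $n^{1/8}$.
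\end{theorem}

The proof uses Maynard's weights \cite{May} and a second moment, an approach due to Banks, Freiberg and Maynard \cite{BFM} (see also Merikoski \cite{Mer}). Those papers use an upper bound for prime pairs, and so find primes in a fixed proportion of the blocks. We need every block. For this we evaluate the correlation of two divisor sums, each of level $N^{0.548}$, and then apply Richert's weighted sieve \cite{Ri} conditionally on the failure of a block. The use of Kloosterman sums with the bilinear form of the linear sieve follows Iwaniec \cite{Iw1,Iw2}. Finally, a counting argument shows that any set of exceptions of size $H^{1-\kappa}$ contains all the differences arising from a suitable choice of blocks.

\section{Notation and Preliminary Lemmas}\label{sec:2}

The letter $p$ denotes a prime, $\gamma$ is Euler's constant, and $e(x)=e^{2\pi ix}$. A bar denotes a multiplicative inverse. In Sections~\ref{sec:2}--\ref{sec:6} the parameter $N$ tends to infinity, and
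\begin{gather*}
\delta=10^{-4},\qquad D_1=N^{0.495},\qquad D_2=N^{0.053},\qquad D=D_1D_2=N^{0.548},\\
w=\log\log\log N,\qquad W=\prod_{p\le w}p,\qquad B=\frac{\phi(W)}W\log N .
\end{gather*}
We fix $\eta\in(0,\delta/4)$ and put $\varepsilon_0=e^{-\delta/(3\eta)}$. Terms $o(1)$ and constants implied by $\ll$ may depend on all fixed data. Constants in $O$-terms that display $\varepsilon$, $\varepsilon_0$ or $\eta$ as a factor are absolute, provided $N$ is large enough.

A positive integer is \emph{rough} if it has no prime factor below $N^\eta$. Let $\cP$ be the set of primes $w<p<N^\eta$. Put $\rho(m)=1$ if no prime in $\cP$ divides $m$, and $\rho(m)=0$ otherwise.

Let $\cT$ be the class of functions
\[
T(m)=\sum_{d_1d_2\mid m}\alpha(d_1)\beta(d_2),
\]
where $\alpha$ and $\beta$ are real, bounded by $1$ in absolute value, and supported on the rough integers up to $D_1$ and $D_2$ respectively. The constant function $1$ lies in $\cT$. We write
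\[
\tau(T)=\sum_{d_1,d_2}\frac{\alpha(d_1)\beta(d_2)}{d_1d_2}.
\]
By counting prime factors, and by Mertens' theorem,
\begin{equation}\label{eq:Tbounds}
|T(m)|\le 3^{2/\eta}\quad(m\le N^2),\qquad \tau(T)=O(\eta^{-2}).
\end{equation}

\begin{lemma}\label{L:mean}
Fix $k\ge1$ and $u>0$, and put $\phi_k(r)=\prod_{p\mid r}(p-k)$. Then
\[
\sum_{r<N^u,\ (r,W)=1}\frac{\mu^2(r)}{\phi_k(r)}=(u+o(1))B .
\]
\end{lemma}

This is \cite[Lemma 3]{GGPY} in dimension one, with the local density equal to $1/(p-k+1)$ for $p>w$ and to $0$ for $p\le w$. Next is the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}.

\begin{lemma}\label{L:fund}
There are numbers $\theta^\pm_d\in[-1,1]$, supported on squarefree products $d\le N^{\delta/3}$ of primes in $\cP$, such that the functions $\theta^\pm(m)=\sum_{d\mid m}\theta_d^\pm$ satisfy $\theta^-\le\rho\le\theta^+$. Moreover, let $g$ be multiplicative, with $0\le g(p)<1$ on $\cP$ and
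\[
\prod_{p\in\cP,\ y\le p<y'}(1-g(p))^{-1}\le C\,\frac{\log y'}{\log y}\qquad(2\le y<y').
\]
Then
\[
\sum_d\theta_d^\pm g(d)=(1+O_C(\varepsilon_0))\prod_{p\in\cP}(1-g(p)).
\]
\end{lemma}

A function $\lambda$ is \emph{well-factorable of level $Q$} if, whenever $Q=Q_1Q_2$ with $Q_i\ge1$, we can write $\lambda=\lambda_1*\lambda_2$ with $|\lambda_i|\le1$ and $\lambda_i$ supported on $[1,Q_i]$. Put $P(z)=\prod_{N^\eta\le p<z}p$. For a finitely supported measure $\nu\ge0$ on the positive integers, let $S(\nu,z)$ be the mass of the integers coprime to $P(z)$.

\begin{lemma}\label{L:Iwaniec}
Fix $0<\varepsilon<1/8$ and let $Q\ge N^{5\eta}$. There are well-factorable functions $\lambda_l^\pm$ of level $Q$, where $1\le l\le l_0(\varepsilon)$, such that for every $\nu$ and every $X>0$,
\begin{align*}
S(\nu,Q^{1/3})&\le \frac{2e^\gamma\eta\log N}{\log Q}\,X\,(1+O(\varepsilon))+\sum_l\sum_{d\mid P(Q^{1/3})}\lambda_l^+(d)r(d),\\
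S(\nu,Q^{1/4})&\ge \frac{2e^\gamma\eta\log N}{\log Q}\,X\,(\log3+O(\varepsilon))-\sum_l\sum_{d\mid P(Q^{1/4})}\lambda_l^-(d)r(d).
\end{align*}
Here $r(d)=\nu\{m: d\mid m\}-X/d$.
\end{lemma}

This is Iwaniec's form of the linear sieve \cite{Iw2}; see also \cite[Lemma 2.2]{Wu}. We have inserted Mertens' formula, the value $2e^\gamma/3$ of the upper sieve function at $3$, and the value $\frac12e^\gamma\log3$ of the lower one at $4$.

Weil's bound for Kloosterman sums gives the following standard estimate by completion.

\begin{lemma}\label{L:Weil}
For any interval of length at most $U$, any integers $\Lambda$ and $Q\ge1$, and any $\varepsilon>0$, the sum of $e(\Lambda\bar d/Q)$ over the $d$ in the interval with $(d,Q)=1$ is
\[
\ll_\varepsilon Q^{1/2+\varepsilon}+U(\Lambda,Q)/Q.
\]
\end{lemma}

The last two lemmas are combinatorial. The first is due to Erd\H os \cite{Er}.

\begin{lemma}\label{L:box}
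Let $t,R\ge2$. A subset of $(\bZ\cap[-Y,Y])^t$, $Y\ge1$, that contains no product $Z_0\times\dots\times Z_{t-1}$ with all $|Z_i|=R$ has $O_{t,R}(Y^{t-R^{1-t}})$ elements.
\end{lemma}

The second concerns a class of equations singled out by Ruzsa \cite{Ru}. Results of this type are due to Gir\~ao, Hurley, Illingworth and Michel \cite{GHIM}. We include a proof.

\begin{lemma}\label{L:count}
Let $\Gamma_0,\dots,\Gamma_{t-1}$ be fixed non-zero integers. Suppose that the indices split into two non-empty sets $I,J$ with $\sum_{I}\Gamma_i=\sum_J\Gamma_j=0$. If $A\subset\bZ\cap[-H,H]$ has $\xi H$ elements, then the equation $\sum\Gamma_ix_i=0$ has $\gg\xi^{2^{t-2}}H^{t-1}$ solutions in $A^t$.
\end{lemma}

\begin{proof}
The hyperplane of solutions is spanned by the vectors $\Gamma_j\mathbf e_i-\Gamma_i\mathbf e_j$ with $i\in I$, $j\in J$. It contains the indicator vectors $\mathbf f_1$ of $I$ and $\mathbf f_2$ of $J$. Complete these two to a basis $\mathbf f_1,\dots,\mathbf f_{t-1}$ using vectors of the first kind. Let $\xi_sH^s$ be the number of $(n_1,\dots,n_s)\in\bZ^s$ with $\sum n_l\mathbf f_l\in A^t$. For such vectors every $n_l$ is $O(H)$, by linear independence. We have $\xi_2=\xi^2$, so it suffices to show that $\xi_{s+1}\gg\xi_s^2$.

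Let $\mathbf f_{s+1}=\Gamma_j\mathbf e_i-\Gamma_i\mathbf e_j$. The set $A^2$ meets $O(H)$ cosets of $\bZ(\Gamma_j,-\Gamma_i)$. Call a pair in $A^2$ \emph{poor} if its coset contains fewer than $c\xi_sH$ elements of $A^2$. There are $O(c\xi_sH^2)$ poor pairs. Once $n_3,\dots,n_s$ are fixed, the coordinates $(x_i,x_j)$ of $\sum n_l\mathbf f_l$ determine $(n_1,n_2)$. Hence $(x_i,x_j)$ is poor for only $O(c\xi_sH^s)$ of our vectors, which is at most half of them if $c$ is a small constant. Each of the others admits at least $c\xi_sH$ values of $n_{s+1}$.
\end{proof}

\section{Initial Considerations}\label{sec:3}

Let $L_i(n)=a_in+b_i$ $(1\le i\le k)$ be a fixed admissible family of distinct forms. Admissible forms are primitive, so $a_ib_j-a_jb_i\neq0$ for $i\ne j$. For large $N$, all prime factors of these determinants and of the $a_i$ divide $W$. Choose $n_0$ so that every $L_i(n_0)$ is coprime to $W$. For $n\equiv n_0\pmod W$, the number $L_i(n)$ is then rough exactly when $\rho(L_i(n))=1$.

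Fix a smooth function $\Phi\ge0$, supported on $[1,2]$, with integral $1$. Write
\[
\langle f\rangle=\frac WN\sum_{n\equiv n_0\ (W)}\Phi\Big(\frac nN\Big)f(n).
\]

The letters $r,r_i$ will denote squarefree products of primes in $\cP$. Put
\[
g(p)=\frac1{p-k+1},\qquad
\psi_p(m)=\begin{cases}-1&\text{if }p\mid m,\\ 1/(p-k)&\text{if }p\nmid m,\end{cases}
\qquad \psi_r=\prod_{p\mid r}\psi_p,
\]
and extend $g$ multiplicatively. Let $F$ be a fixed bounded function on $[0,\infty)^k$, continuous almost everywhere and supported on $u_1+\dots+u_k\le\eta/2$. Our sieve weight is the square of
\begin{equation}\label{eq:Psi}
\Psi(m_1,\dots,m_k)=\sum_{r_1,\dots,r_k}F\Big(\frac{\log r_1}{\log N},\dots,\frac{\log r_k}{\log N}\Big)\prod_{i=1}^k\psi_{r_i}(m_i).
\end{equation}
This is Maynard's weight, written in an orthogonal basis. For a set $I$ of indices, let $\Psi_I$ be obtained from $\Psi$ by putting $m_i=1$ for $i\in I$. Inside $\langle\cdot\rangle$ these functions are evaluated at $m_i=L_i(n)$. We have
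\begin{equation}\label{eq:drop}
\Psi=\Psi_I\quad\text{whenever } \rho(m_i)=1\text{ for all }i\in I .
\end{equation}

Expanding the $\psi_p$ shows that $\Psi_I$ is a linear combination of products $\prod_{j\notin I}1_{d_j\mid m_j}$ with $\prod d_j\le N^{\eta/2}$. Its coefficients are
\begin{equation}\label{eq:coeff}
\ll\prod_{p\in\cP}\Big(1+\frac1{p-k}\Big)^k\ll(\log N)^k .
\end{equation}
In particular $|\Psi|\le N^{o(1)}$ for $N\le n\le2N$.

Define
\[
J_I=\int\Big(\int F\prod_{i\in I}du_i\Big)^2\prod_{j\notin I}du_j,\qquad
\sigma(\theta^\pm)=B\sum_d\theta_d^\pm g(d).
\]
Lemma~\ref{L:fund} and Mertens' formula give
\begin{equation}\label{eq:sigma}
\sigma(\theta^\pm)=\frac{e^{-\gamma}}\eta\,(1+O(\varepsilon_0)).
\end{equation}
Theorem~\ref{th:3} will be deduced from the following asymptotic formulae.

\begin{theorem}\label{th:4}
Let $|I|\le2$. For $i\in I$ let $\theta_i\in\{\theta^+,\theta^-\}$ and $T_i\in\cT$. Then, uniformly in the $T_i$,
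\begin{equation}\label{eq:main}
\Big\langle\Psi_I^2\prod_{i\in I}\theta_i(L_i)T_i(L_i)\Big\rangle
=B^k\Big(J_I\prod_{i\in I}\sigma(\theta_i)\tau(T_i)+o(1)\Big).
\end{equation}
Also, for each $i$,
\begin{equation}\label{eq:prime}
\big\langle\Psi_{\{i\}}^2\,1_{L_i\text{ \rm prime}}\big\rangle=B^k\big(J_{\{i\}}+o(1)\big).
\end{equation}
\end{theorem}

When $|I|=2$ the moduli in \eqref{eq:main} exceed $N$. We deal with this difficulty first.

\section{Evaluation of a Correlation Sum}\label{sec:4}

\begin{lemma}\label{L:corr}
Let $L(n)=an+b$ and $L'(n)=a'n+b'$ be two of our forms. Let $T,T'\in\cT$ have coefficients $\lambda=\alpha*\beta$ and $\lambda'=\alpha'*\beta'$. Suppose that $q\le N^\delta$ and that all prime factors of $q$ are below $N^\eta$. Then, for any integer $c$,
\[
\sum_{n\equiv c\ (q)}\Phi\Big(\frac nN\Big)T(L(n))T'(L'(n))
=\frac Nq\sum_{(d,f)=1}\frac{\lambda(d)\lambda'(f)}{df}+O(N^{0.999}).
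\]
\end{lemma}

\begin{proof}
Put $\Delta=a'L(n)-aL'(n)=a'b-ab'\ne0$. We must count $n\equiv c\pmod q$ with $d\mid L(n)$ and $f\mid L'(n)$. The rough numbers $d,f$ are coprime to $aa'\Delta q$. Hence there are no solutions unless $(d,f)=1$, and in that case the solutions form a single class $n_1\pmod{qdf}$.

Write $L(n_1)=dm$. Then $dm\equiv L(c)\pmod{aq}$ and $a'dm\equiv\Delta\pmod f$. Thus $m\equiv C_f\bar d\pmod{aqf}$, where $C_f$ is independent of $d$ and
\begin{equation}\label{eq:Cf}
a'C_f\equiv\Delta\pmod f .
\end{equation}
Since $n_1/(qdf)=m/(aqf)-b/(aqdf)$, Poisson summation gives
\[
\sum_{n\equiv n_1\ (qdf)}\Phi\Big(\frac nN\Big)
=\sum_{l\in\bZ}e\Big(\frac{lC_f\bar d}{aqf}\Big)\int\Phi\Big(\frac{qdf\xi-b/a}{N}\Big)e(-l\xi)\,d\xi .
\]
The term $l=0$ produces the main term.

For the other terms, write $d=d_1d_2$ and $f=f_1f_2$ according to the convolutions. Restrict to dyadic ranges $U_i\le d_i<2U_i$ and $V_i\le f_i<2V_i$, where $U_i,V_i\le D_i$. Put $M=U_1U_2V_1V_2$ and $H=qMN^{\varepsilon-1}$, with $\varepsilon>0$ small. Repeated integration by parts disposes of $|l|>H$.

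The integrand is supported on $\xi\asymp N/(qM)$. Mellin inversion of the function $u\mapsto\Phi(u-b/(aN))$ separates the variables $d_i,f_i$ at a bounded cost. The contribution of the given ranges is therefore $\ll N|\Sigma|/(qM)$ for some sum
\[
\Sigma=\sum_{0<|l|\le H}\ \sum_{(d_1d_2,f_1f_2)=1}
\omega(l)\alpha(d_1)\beta(d_2)\alpha'(f_1)\beta'(f_2)\,
e\Big(\frac{lC_{f_1f_2}\overline{d_1d_2}}{aqf_1f_2}\Big).
\]
Here $|\omega(l)|=1$, and the other coefficients have been multiplied by factors of modulus $1$.

Apply Cauchy's inequality in $d_1$ and $f_1$. Then let $d_1$ run over all integers in its range that are coprime to $aqf_1$. On expanding the square we obtain, for each $f_1$ and each pair of triples $(l,d_2,f_2)$, $(l',d_2',f_2')$, a sum
\[
\sum_{\substack{U_1\le d_1<2U_1\\(d_1,Q)=1}}e\Big(\frac{\Lambda\bar d_1}{Q}\Big),\qquad Q=aqf_1f_2f_2',
\]
where
\[
\Lambda=lC_{f_1f_2}\overline{d_2}\,f_2'-l'C_{f_1f_2'}\overline{d_2'}\,f_2 .
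\]
The last two inverses are taken modulo $aqf_1f_2$ and $aqf_1f_2'$ respectively. By \eqref{eq:Cf},
\[
(\Lambda,f_1)=(\Xi,f_1),\qquad \Xi=ld_2'f_2'-l'd_2f_2 .
\]
Also $(\Lambda,Q)/Q\le(\Lambda,f_1)/f_1$. So Lemma~\ref{L:Weil} bounds the sum over $d_1$ by
\[
N^\varepsilon(qV_1)^{1/2}V_2+U_1(\Xi,f_1)/f_1 .
\]
Summed over $f_1$, the second term is $\ll U_1N^\varepsilon$ if $\Xi\neq0$, and $\ll U_1V_1$ if $\Xi=0$. By the divisor bound, $\Xi=0$ has $\ll N^\varepsilon HU_2V_2$ solutions. Consequently
\[
|\Sigma|^2\ll N^\varepsilon U_1V_1\Big\{(HU_2V_2)^2\big(q^{1/2}V_1^{3/2}V_2+U_1\big)+HM\Big\}.
\]
Inserting the value of $H$, we find
\begin{align*}
\Big(\frac{|\Sigma|}{qM}\Big)^2
&\ll N^{3\varepsilon}\Big\{\frac{q^{1/2}U_1U_2^2V_1^{5/2}V_2^3+U_1^2U_2^2V_1V_2^2}{N^2}+\frac{U_1V_1}{N}\Big\}\\
&\ll N^{3\varepsilon}\Big\{\frac{q^{1/2}D_1^{7/2}D_2^5}{N^2}+\frac{D_1^2}N\Big\}.
\end{align*}
Now $D_1^{7/2}D_2^5=N^{1.9975}$ and $D_1^2=N^{0.99}$. So the right-hand side is $\ll N^{-0.0024}$ if $\varepsilon$ is small. Summing over the $O(\log^4N)$ dyadic ranges completes the proof.
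\end{proof}

\section{Proof of Theorem \ref{th:4}}\label{sec:5}

Let $A_1,\dots,A_k$ be random squarefree products of primes in $\cP$, such that the events $p\mid A_i$ are all independent and have probability $g(p)$. In this section $\mathbf E$ denotes expectation in this model, and $\Psi_I$ is evaluated at $(A_1,\dots,A_k)$ when it appears under $\mathbf E$.

Let $\cC$ be the event that the $A_i$ are pairwise coprime. Its probability is $1-O(k^2/w)$. The odds of $p\mid A_i$ are $1:(p-k)$. So, given $\cC$, distinct primes remain independent and $p$ divides $A_i$ with probability exactly $1/p$. It follows that the conditional probability that $d_j\mid A_j$ for all $j$ is $1/(d_1\cdots d_k)$ if the $d_j$ are pairwise coprime, and $0$ otherwise. This equals the density, within the class $n_0\pmod W$, of the $n$ with $d_j\mid L_j(n)$ for all $j$.

Expand $\Psi_I^2\prod_{i\in I}\theta_i(L_i)$ into such divisibility conditions. Each soluble system, together with $n\equiv n_0\pmod W$, defines one class to a modulus
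\[
q\le WN^{\eta+2\delta/3}\le N^\delta .
\]
By \eqref{eq:coeff}, the absolute values of the coefficients sum to at most $N^\delta$. To each class we apply Lemma~\ref{L:corr} if $|I|=2$. If $|I|\le1$ we count directly, with error $O(D)$. Since $d$ and $f$ are rough, removing the condition $(d,f)=1$ changes the sum in the main term of Lemma~\ref{L:corr} by $\ll N^{-\eta}$. So the left-hand side of \eqref{eq:main} equals
\begin{equation}\label{eq:model}
\mathbf E\Big[\Psi_I^2\prod_{i\in I}\theta_i(A_i)\ \Big|\ \cC\Big]\Big(\prod_{i\in I}\tau(T_i)+o(1)\Big)+o(1).
\end{equation}

We first evaluate the expectation without the conditioning. The variable $\psi_p(A_j)$ has mean $0$ and variance $1/(p-k)$. Hence the $\psi_r(A_j)$ are orthogonal, with mean square $1/\phi_k(r)$. Also $\psi_r(1)=1/\phi_k(r)$. Therefore
\begin{equation}\label{eq:Parseval}
\mathbf E\Psi_I^2=\sum_{(r_j)_{j\notin I}}\prod_{j\notin I}\frac1{\phi_k(r_j)}
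\Big(\sum_{(r_i)_{i\in I}}F\prod_{i\in I}\frac1{\phi_k(r_i)}\Big)^2
=B^{k+|I|}(J_I+o(1)),
\end{equation}
with $F$ evaluated as in \eqref{eq:Psi}. For the last step, note that by Lemma~\ref{L:mean} the measure with mass $1/(B\phi_k(r))$ at $\log r/\log N$ converges weakly to Lebesgue measure on $[0,\eta)$. The variables $\theta_i(A_i)$, $i\in I$, are independent of each other and of $\Psi_I$, and have means $\sigma(\theta_i)/B$. This gives the main term of \eqref{eq:main}.

It remains to show that the complement of $\cC$ contributes $o(B^k)$. Let $p\in\cP$, and let $I'$ be a set of at most two indices outside $I$. Suppose that $p\mid A_j$ for $j\in I'$. Then $\psi_{pr}(A_j)=-\psi_r(A_j)$ for these $j$. So $\Psi_I$ has an orthogonal expansion in which $p\nmid r_j$ for $j\in I'$, still with coefficients $\ll B^{|I|}$. As in \eqref{eq:Parseval},
\begin{equation}\label{eq:coll1}
\mathbf E\Big[\Psi_I^2\prod_{j\in I'}1_{p\mid A_j}\Big]\ll p^{-|I'|}B^{k+|I|}.
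\end{equation}
Next, $|\theta^\pm|\le\Theta$, where $\Theta=2\theta^+-\theta^-$. By Lemma~\ref{L:fund} the mean of $\Theta$ is $\ll1/B$, and this stays true if the single value $g(p)$ is changed to $1/2$. As $\Theta\ge0$, its mean given $p\mid A_i$ is also $\ll1/B$. Thus
\begin{equation}\label{eq:coll2}
\mathbf E|\theta^\pm(A_i)|\ll\frac1B,\qquad \mathbf E\big[|\theta^\pm(A_i)|1_{p\mid A_i}\big]\ll\frac1{pB}.
\end{equation}
By \eqref{eq:coll1}, \eqref{eq:coll2} and independence, the event that $p$ divides two specified $A_j$ contributes $\ll B^k/p^2$. Summing over $p>w$ proves \eqref{eq:main}.

For \eqref{eq:prime}, expand $\Psi_{\{i\}}^2$ in the same way. Each soluble system places $L_i(n)$ in a reduced class modulo $a_iW\prod_{j\ne i}d_j$. We apply the Bombieri--Vinogradov theorem with divisor weights (as in \cite[Lemma 1]{GGPY}) and partial summation. Since all prime factors of $a_i$ divide $W$, the left-hand side of \eqref{eq:prime} becomes
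\[
\frac{1+o(1)}B\,\mathbf E\big[\Psi_{\{i\}}^2\ \big|\ \cC'\big]+o(1).
\]
Here $\cC'$ is the event that the $A_j$ with $j\neq i$ are pairwise coprime. Indeed, given $\cC'$, the probability of $p\mid A_j$ is exactly $1/(p-1)$. Now \eqref{eq:Parseval} and \eqref{eq:coll1} give \eqref{eq:prime}. \qed

\section{Proof of Theorem \ref{th:3}}\label{sec:6}

We first show that the averages of the functions in $\cT$ suffice to detect numbers with at most two prime factors.

\begin{lemma}\label{L:Richert}
There is an absolute constant $c_0>0$ with the following property. Fix $C$, and let $N$ be large. Let $\nu$ be a probability measure on the squarefree rough integers in $(1,CN]$ such that
\[
\Big|\int T\,d\nu-\tau(T)\Big|\le c_0\eta\qquad(T\in\cT).
\]
Then the support of $\nu$ contains a prime or an $E_2$-number with no prime factor below $D^{1/4}$.
\end{lemma}

\begin{proof}
Put $z=D^{1/4}$, $y=D^{9/10}=N^{0.4932}$ and $\varpi_p=1-\log p/\log y$. Let $\nu_p$ be the restriction of $\nu$ to the multiples of $p$, and consider
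\[
\mathcal W=0.97\,S(\nu,z)-\sum_{z\le p<y}\varpi_pS(\nu_p,z).
\]
If a squarefree $m\le CN$ has at least three prime factors, then
\[
\sum_{p\mid m,\ p<y}\varpi_p\ge\sum_{p\mid m}\varpi_p\ge3-\frac{\log m}{\log y}>0.97,
\]
because $1/0.4932<2.028$. So it suffices to prove that $\mathcal W>0$.

Apply the lower bound of Lemma~\ref{L:Iwaniec} to $\nu$, with $X=1$ and $Q=D$. Divide $[z,y)$ into $O(1/\varepsilon)$ intervals $[Y',Y)$ with $Y\le Y'D^\varepsilon$. For $p\in[Y',Y)$ put $Q=D/Y$, so that $Q^{1/3}\le z$. Then $S(\nu_p,z)\le S(\nu_p,Q^{1/3})$, and we apply the upper bound with $X=1/p$.

With $r(d)=\nu\{m: d\mid m\}-1/d$, the remainders consist of $O_\varepsilon(1)$ sums of the shapes
\[
\sum_{d\mid P(z)}\lambda_l^-(d)r(d),\qquad
\sum_{Y'\le p<Y}\varpi_p\sum_{d\mid P(Q^{1/3})}\lambda_l^+(d)r(pd).
\]
Factor $\lambda_l^-$ with levels $D_1,D_2$. Factor $\lambda_l^+$ with levels $D_1/Y$ and $D_2$, which is possible since $Y\le y<D_1$. The restriction on the prime factors of $d$ passes to both factors. In the second sum we join $p$ to the first factor. The resulting coefficient is at most $1$, as $p$ is the largest prime factor of its argument. Each remainder thus has the form
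\[
\sum_d\mu^2(d)(\alpha*\beta)(d)\,r(d)=\int T\,d\nu-\tau(T)+o(1)
\]
with $T\in\cT$. Here we used that $\nu$ is supported on squarefree numbers, and that the non-squarefree rough $d$ contribute $\ll N^{-\eta}$ to $\tau(T)$.

Mertens' theorem now gives
\[
\mathcal W\ge\frac{2e^\gamma\eta}{0.548}\Big(0.97\log3-\int_{1/4}^{9/10}\frac{1-10v/9}{v(1-v)}\,dv-O(\varepsilon)\Big)-O_\varepsilon(c_0\eta)-o(1).
\]
The integral equals $\log3.6-\frac19\log7.5<1.058$, whereas $0.97\log3>1.065$. The lemma follows on choosing first $\varepsilon$ and then $c_0$ small enough.
\end{proof}

We now choose the parameters. Let $\eta$ be small in terms of $t$; in particular $\varepsilon_0\le\eta^{20}$. Put $\varepsilon=\eta^{11}$. Let $K$ be large in terms of $t$ and $\eta$, and put $k=tK$. Write
\[
v=\frac\eta{2t},\qquad v_0=\frac{\varepsilon v}{4K\log K},\qquad
f(u)=\begin{cases}1/u&\text{if }v_0\le u\le Kv_0,\\0&\text{otherwise.}\end{cases}
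\]
Let $F$ be the product, over the $t$ blocks, of the function
\[
F_*(u_1,\dots,u_K)=1_{u_1+\dots+u_K\le v}\prod_{i=1}^Kf(u_i)
\]
of the variables belonging to the block. Denote by $J_0,J_1,J_2$ the values of $J_I$ when $I$ consists of $0$, $1$ or $2$ indices from a single block.

Put $I_1=\int f=\log K$ and $I_2=\int f^2=(1-1/K)/v_0$. A variable with density $f^2/I_2$ has mean $I_1/I_2\le\varepsilon v/(2K)$. By Markov's inequality, a sum of $K-1$ such variables exceeds $v/2$ with probability at most $\varepsilon$. Also $Kv_0\le v/2$. Hence, apart from a common factor coming from the other blocks,
\[
J_0\le I_2^K,\qquad J_1\ge(1-\varepsilon)I_1^2I_2^{K-1},\qquad J_2\le I_1^4I_2^{K-2}.
\]
It follows that
\begin{equation}\label{eq:J}
J_0J_2\le(1+O(\varepsilon))J_1^2,\qquad
M:=\frac{e^{-\gamma}}{\eta}\,\frac{KJ_1}{J_0}\ge\frac{\varepsilon\log K}{20\,t}.
\end{equation}
Thus $M$ is as large as we please when $K$ is large.

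Give each $n\equiv n_0\pmod W$ a probability proportional to $\Phi(n/N)\Psi^2$, and write $\bP$ and $\bE$ for this distribution. By \eqref{eq:main}, the normalizing factor is $\langle\Psi^2\rangle=B^k(J_0+o(1))$. For a block $\cL_j$ and $T\in\cT$, put $T^\circ=T-\tau(T)$ and
\[
X_j=\sum_{L\in\cL_j}\rho(L(n)),\qquad Y_j(T)=\sum_{L\in\cL_j}\rho(L(n))\,T^\circ(L(n)).
\]

\begin{lemma}\label{L:var}
For large $N$ we have $\bE(X_j-M)^2\le\eta^{10}M^2$, and $\bE Y_j(T)^2\le\eta^{10}M^2$ for all $T\in\cT$.
\end{lemma}

\begin{proof}
In every term we first use \eqref{eq:drop} to replace $\Psi$ by $\Psi_I$, and then compare $\rho$ with $\theta^\pm$. From \eqref{eq:sigma}, \eqref{eq:main} and \eqref{eq:J},
\[
\bE X_j=(1+O(\varepsilon_0))M,\qquad \bE X_j(X_j-1)\le(1+O(\varepsilon_0+\varepsilon))M^2 .
\]
So $\bE(X_j-M)^2\le2M+O(\eta^{11})M^2$, which gives the first assertion.

By \eqref{eq:Tbounds}, the diagonal terms of $\bE Y_j(T)^2$ contribute at most $C(\eta)M$, where $C(\eta)$ depends only on $\eta$. Consider an off-diagonal term, and let a prime mark the functions evaluated at the second form. If $\rho\rho'$ is replaced by $\theta^+\theta^{+\prime}$, the term is $o(1)$. This follows from \eqref{eq:main} by linearity, because the main terms for $T$ and $\tau(T)\cdot1$ cancel.

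To bound the effect of the replacement, let $T^*\in\cT$ have coefficients $|\alpha|,|\beta|$. Then $|T^\circ|\le T^*+\tau(T^*)$, and
\[
0\le\theta^+\theta^{+\prime}-\rho\rho'\le(\theta^+-\theta^-)\theta^{+\prime}+\theta^+(\theta^{+\prime}-\theta^{-\prime}).
\]
We apply \eqref{eq:main} once more, together with \eqref{eq:Tbounds}, \eqref{eq:sigma} and \eqref{eq:J}. The total effect is $O(\varepsilon_0\eta^{-4})M^2$. Hence
\[
\bE Y_j(T)^2\le C(\eta)M+O(\eta^{16})M^2,
\]
and the second assertion follows since $M$ is large.
\end{proof}

Let $\cF_j$ be the event that no form in $\cL_j$ takes a value which is a prime or an $E_2$-number free of primes below $D^{1/4}$. We claim that
\begin{equation}\label{eq:fail}
\bP(\cF_j)<\eta^2/t .
\end{equation}
Suppose not. Lemma~\ref{L:var} and Cauchy's inequality give
\[
\bE[1_{\cF_j}X_j]\ge\bP(\cF_j)M-\bP(\cF_j)^{1/2}\eta^5M\ge\tfrac12\bP(\cF_j)M .
\]
Define a probability measure on the rough integers by
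\[
\nu(m)=\frac{\bE\big[1_{\cF_j}\,\rho(m)\,\#\{L\in\cL_j: L(n)=m\}\big]}{\bE[1_{\cF_j}X_j]}.
\]
For every $T\in\cT$ we have
\[
\Big|\int T\,d\nu-\tau(T)\Big|=\frac{|\bE[1_{\cF_j}Y_j(T)]|}{\bE[1_{\cF_j}X_j]}
\le\frac{2\eta^5}{\bP(\cF_j)^{1/2}}\le2\sqrt t\,\eta^4\le\frac{c_0\eta}2 .
\]
Since $|\Psi|\le N^{o(1)}$, the integers divisible by the square of a prime $p\ge N^\eta$ have $\nu$-mass at most $N^{-\eta+o(1)}$. After discarding them and renormalizing, we may apply Lemma~\ref{L:Richert}. Its conclusion contradicts the definition of $\cF_j$. This proves \eqref{eq:fail}.

Finally, let $Z$ be the number of forms in $\cL_0$ with a prime value. By \eqref{eq:drop} and \eqref{eq:prime}, $\bE Z=(e^\gamma\eta+o(1))M$. Also $\bE Z^2\le\bE X_0^2\le2M^2$. Therefore
\[
\bP(Z>0)\ge\frac{(\bE Z)^2}{\bE Z^2}\ge\eta^2 .
\]
Comparing with \eqref{eq:fail}, we find for every large $N$ some $n\in[N,2N]$ for which $Z>0$ and none of the $\cF_j$ occurs. As $D^{1/4}=N^{0.137}$, this proves Theorem~\ref{th:3}. The choice of $\eta$ and $K$ involved only $t$ and effective absolute constants. Only the threshold for $N$ depends on the forms. \qed

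\section{Chains of Linear Forms}\label{sec:7}

A \emph{chain for $h$} consists of integral linear forms $\ell_0,\dots,\ell_{t-1}$ in a variable $x$, with leading coefficients $a_i>0$, together with multipliers $u_i,v_i\in\{1,2,3,5\}$ and non-zero integers $c_i$. The forms need not be distinct, and we put $\ell_t=\ell_0$. We require that
\begin{equation}\label{eq:link}
v_i\ell_{i+1}-u_i\ell_i=c_ih\qquad(0\le i<t),
\end{equation}
that $u_0$ and $v_{t-1}$ are primes, and that for $0<i<t$ exactly one of $v_{i-1}$ and $u_i$ equals $1$.

\begin{lemma}\label{L:chain}
Let $u_i,v_i$ be the multipliers of a chain. Let $m_0=m_t$ be a prime, and let each of $m_1,\dots,m_{t-1}$ be a prime or an $E_2$-number. Suppose that all the $m_i$ are coprime to $30$. Then for some $i$, both $u_im_i$ and $v_im_{i+1}$ are $E_2$-numbers.
\end{lemma}

\begin{proof}
The number $u_0m_0$ is an $E_2$-number. Let $i<t$ be the largest index for which $u_im_i$ is one. If $i=t-1$, then $v_im_{i+1}=v_{t-1}m_0$ is an $E_2$-number. If $i<t-1$, then exactly one of $v_im_{i+1}$ and $u_{i+1}m_{i+1}$ is an $E_2$-number. By the choice of $i$, it is the first.
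\end{proof}

Put $\Gamma_i=60c_i/(u_ia_i)$. By \eqref{eq:link} we have $v_ia_{i+1}=u_ia_i$, and so
\[
\frac{\ell_{i+1}}{a_{i+1}}-\frac{\ell_i}{a_i}=\frac{\Gamma_ih}{60}.
\]
Summing over $i$ shows that $\sum\Gamma_i=0$.

\begin{lemma}\label{L:exist}
Suppose that $4\mid h$ or that $h$ is odd. Then there is a chain for $h$, with $5\le t\le9$, such that
\begin{enumerate}
\item its forms are admissible, and the $a_i$ have no prime factor above $5$;
\item every $|c_i|$ equals $1$ if $4\mid h$, and equals $1$ or $2$ if $h$ is odd;
\item the $\Gamma_i$ are integers of size at most $60$, and two of them have sum zero.
\end{enumerate}
\end{lemma}

\begin{proof}
There are five cases. In the first three we write $h=2s$, so that $s$ is even.

\smallskip\noindent\emph{Case 1: $12\mid h$.}
\begin{align*}
\ell_i&:\ x,\ x+s,\ x-s,\ x-2s,\ x,\ x+s,\ x-s;\\
(u_i,v_i)&:\ (2,2),\ (1,1),\ (2,2),\ (1,1),\ (2,2),\ (1,1),\ (2,2);\\
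c_i&:\ 1,-1,-1,1,1,-1,1;\\
\Gamma_i&:\ 30,-60,-30,60,30,-60,30.
\end{align*}

\noindent\emph{Case 2: $20\mid h$ and $3\nmid h$.}
\begin{align*}
\ell_i&:\ x,\ 3x+2s,\ 3x+s,\ 3x-s,\ 3x-2s;\\
(u_i,v_i)&:\ (3,1),\ (2,2),\ (1,1),\ (2,2),\ (1,3);\\
c_i&:\ 1,-1,-1,-1,1;\\
\Gamma_i&:\ 20,-10,-20,-10,20.
\end{align*}

\noindent\emph{Case 3: $4\mid h$ and $(h,15)=1$.}
\begin{align*}
\ell_i&:\ x,\ 3x+2s,\ 15x+8s,\ 15x+7s,\ 3x+s,\\
&\qquad 3x-s,\ 15x-7s,\ 15x-8s,\ 5x-2s;\\
(u_i,v_i)&:\ (3,1),\ (5,1),\ (2,2),\ (1,5),\ (1,1),\ (5,1),\ (2,2),\ (1,3),\ (1,5);\\
c_i&:\ 1,-1,-1,-1,-1,-1,-1,1,1;\\
\Gamma_i&:\ 20,-4,-2,-4,-20,-4,-2,4,12.
\end{align*}

\noindent\emph{Case 4: $h=s$ is odd and $3\nmid h$.}
\begin{align*}
\ell_i&:\ x,\ 2x+s,\ 4x+3s,\ 6x+5s,\ 2x+s;\\
(u_i,v_i)&:\ (2,1),\ (2,1),\ (3,2),\ (1,3),\ (1,2);\\
c_i&:\ 1,1,1,-2,-1;\\
\Gamma_i&:\ 30,15,5,-20,-30.
\end{align*}

\noindent\emph{Case 5: $h=3s$ is odd.}
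\begin{align*}
\ell_i&:\ x,\ 2x+3s,\ 2x+s,\ 2x-5s,\ 2x-3s;\\
(u_i,v_i)&:\ (2,1),\ (3,3),\ (1,1),\ (3,3),\ (1,2);\\
c_i&:\ 1,-2,-2,2,1;\\
\Gamma_i&:\ 30,-20,-60,20,30.
\end{align*}

Everything except admissibility can be read from these lists. For each prime $p$ we need a residue $x$ at which no form vanishes modulo $p$. If $p=2$ or $p\mid s$, we take $x=1$. If $p$ exceeds the number of distinct forms, a suitable residue exists by counting. This leaves nothing in Case~1. The remaining primes $p\nmid s$ are covered by the following choices:
\[
\begin{array}{ll}
\text{Case 2:}& x\equiv1\ (3);\\
\text{Case 3:}& x\equiv-s\ (3),\quad x\equiv-s\ (5),\quad x\equiv3s\ (7);\\
\text{Case 4:}& x\equiv2s\ (3);\\
\text{Case 5:}& x\equiv2s\ (3),\quad x\equiv3s\ (5).
\end{array}
\]
This proves the lemma.
\end{proof}

If $4\nmid h$, there is no admissible chain with all $|c_i|=1$. To see this, note that $\prod u_i=\prod v_i$. So $\prod u_iv_i$ is a square with $t+1$ prime factors, and $t$ is odd. Choose $x$ so that all the $\ell_i(x)$ are odd and positive. One of the two multiplicative functions mentioned in the introduction then equals $-1$ at each of the $t$ numbers $u_i\ell_i(x)\cdot v_i\ell_{i+1}(x)$. This is impossible, since their product is a square. Thus the modulus $4$ in Theorem~\ref{th:1} cannot be reduced by a different choice of chains.

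\section{Proofs of Theorems 1--2 and Corollaries}\label{sec:8}

We prove the two theorems together. Consider $H$ consecutive terms of a progression with common difference $d$. Call a term $h$ \emph{exceptional} if $4\mid h$ and $h\notin\cD$, or if $h$ is odd and $h,2h\notin\cD$. Let $E$ be the number of exceptional terms. We may assume that $E>0$.

Fix an integer $K\ge\max_{t\le9}K_0(t)$, and put
\[
R=9K,\qquad W_0=\prod_{p\le R}p .
\]
These are absolute constants. Sort the terms by the residue of their index modulo $60W_0$. We obtain an exceptional term $h$ for which the set
\[
A=\{x\in\bZ:\ h+60W_0dx\text{ is an exceptional term}\}\subset[-H,H]
\]
has at least $E/(60W_0)$ elements. All these terms are congruent to $h$ modulo $4$, so they are exceptional for the same reason as $h$. Take the chain for $h$ given by Lemma~\ref{L:exist}.

Let $\mathcal Z$ be the set of integer vectors $(z_0,\dots,z_{t-1})$ with $1\le z_0\le H$ and
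\begin{equation}\label{eq:steps}
z_{i+1}-z_i\in\{\Gamma_ix:\ x\in A\}\qquad(0\le i<t),
\end{equation}
where $z_t=z_0$. All their coordinates are $O(H)$. These vectors correspond bijectively to the choices of $z_0$ and of a solution of $\sum\Gamma_ix_i=0$ in $A^t$. By property (3) of Lemma~\ref{L:exist} and the relation $\sum\Gamma_i=0$, Lemma~\ref{L:count} applies. It gives
\begin{equation}\label{eq:Zlower}
|\mathcal Z|\gg(E/H)^{2^{t-2}}H^t,
\end{equation}
with an absolute implied constant.

We claim that $\mathcal Z$ contains no product $Z_0\times\dots\times Z_{t-1}$ with all $|Z_i|=R$. Suppose that it does. Choose $x_0$ so that every $\ell_i(x_0)$ is coprime to $W_0$, and define
\[
L_{i,z}(n)=\ell_i\big(x_0+W_0(n+dz)\big)\qquad(z\in Z_i).
\]
For fixed $i$ these are $9K$ distinct forms. We can therefore choose successively $K$ of them for each $i$, so that all $tK$ chosen forms are distinct. Call the resulting blocks $\cL_0,\dots,\cL_{t-1}$.

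This family is admissible. A prime $p\le R$ divides none of its values. A prime $p>R$ exceeds the number of forms and divides none of their leading coefficients.

By Theorem~\ref{th:3} and Lemma~\ref{L:chain}, for infinitely many $n$ there are an index $i$ and elements $z\in Z_i$, $z'\in Z_{i+1}$ (indices modulo $t$) such that
\[
u_iL_{i,z}(n)\quad\text{and}\quad v_iL_{i+1,z'}(n)
\]
are both $E_2$-numbers. Some single triple $(i,z,z')$ occurs for infinitely many $n$. By \eqref{eq:steps} we have $z'-z=\Gamma_ix$ with $x\in A$. Then \eqref{eq:link} gives
\[
v_iL_{i+1,z'}(n)-u_iL_{i,z}(n)=c_ih+u_ia_iW_0d\,(z'-z)=c_i(h+60W_0dx).
\]
Hence $|c_i|h'\in\cD$, where $h'=h+60W_0dx$ is an exceptional term. By property (2) of Lemma~\ref{L:exist}, this contradicts the definition of an exceptional term. The claim follows.

Lemma~\ref{L:box} now gives $|\mathcal Z|\ll H^{t-R^{1-t}}$. Comparing with \eqref{eq:Zlower} and using $t\le9$, we conclude that
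\[
E\ll H^{1-\kappa},\qquad \kappa=2^{-7}R^{-8}.
\]
This proves Theorems~\ref{th:1} and \ref{th:2}, with effective constants.

For Corollary~\ref{cor:1}, Theorem~\ref{th:1} supplies $H/4-O(H^{1-\kappa})$ multiples of $4$ in $\cD\cap[1,H]$. The pairs $\{h,2h\}$ with $h\le H/2$ odd are disjoint and contain no multiple of $4$. By Theorem~\ref{th:2} they supply a further $H/4-O(H^{1-\kappa})$ elements, and \eqref{eq:half} follows.

Corollary~\ref{cor:2} follows from Theorem~\ref{th:1} on taking $H_0$ so large that the bound for the number of exceptions is less than $H_0$. \qed

\end{document}
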